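\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{problem}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Der}{\operatorname{Der}}

\begin{document}

\title{Moduli of surfaces near the Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Counting moduli is one of the oldest problems of surface theory. By the count of Noether and Enriques, a minimal complex surface of general type has at least $10\chi-2K^2$ moduli. Enriques expected this number to be positive for surfaces with $p_g=4$ and birational canonical map, and so conjectured that they satisfy $K^2\le 24$.

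The actual limit for the volume is set by the Bogomolov--Miyaoka--Yau inequality
$$\Delta:=3c_2-K^2=4(9\chi-K^2)\ge 0,$$
and Bauer and Catanese \cite{BC} found a surface of Enriques' kind which attains it, with $K^2=45$. Their surface has no moduli at all. Indeed $\Delta=0$ characterizes ball quotients, and these are rigid (cf. \cite{CV}).

Just below the line $\Delta=0$ rigidity is lost. Following Sommese \cite{So}, take a ball quotient fibred over a curve, and make a base change of large degree with few branch points. Then $K^2$ is large, $\Delta$ stays bounded, and the branch points can move. Rigid surfaces with $\Delta/K^2\to 0$ exist too (cf. \cite{SU}).

\begin{problem}
How many moduli can a surface have when $\Delta$ is small compared to $K^2$? Do they all come from Sommese's construction?
\end{problem}

Catanese \cite{Ca} proved the general upper bound $10\chi+3K^2+108$ for the number of moduli, later slightly improved in \cite{GP}. The closest earlier result is due to Reider \cite{Re1}: if $K$ is ample and $K^2\ge\frac83c_2$, then $h^1(T_S)\le 9\Delta$. He also related $H^1(T_S)$ to certain effective divisors on $S$. Further developments of his method are in \cite{Re2} and \cite{KS}. These bounds are linear in the Chern numbers. We shall see that, once base changes are set aside, the right bound is $\Delta^2/K^2$.

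Let $\M$ be an irreducible subvariety of the moduli space of minimal surfaces of general type. Its \emph{generic member} is the corresponding surface over the algebraic closure $k$ of $\C(\M)$. A pencil on it may be irrational or have base points. Its members, of geometric genus $g$, trace out a point or a curve $\Sigma$ in the moduli space $M_g$, which we call the \emph{moduli image} of the pencil. We say that $\Sigma$ \emph{depends on at most $\beta$ parameters} if it is defined over a subfield of $k$ of transcendence degree at most $\beta$ over $\C$.

\medskip
\noindent{\bf Main Theorem.} {\em Let $\M$ be an irreducible subvariety of the moduli space of minimal surfaces of general type, and set
$$\beta:=2720\,\frac{\Delta^2}{K^2}.$$
If $\dim\M>\beta$, then the generic member of $\M$ has a pencil, with general curve $\Phi$, such that

1) $K\cdot\Phi\le 4\Delta$ and $\dim\M\le \beta+4\Delta/(K\cdot \Phi)$;

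2) the moduli image of the pencil depends on at most $\beta$ parameters.}
\medskip

Both terms of the bound have the optimal order of magnitude (Proposition \ref{examples}).

The statement is strongest when $\beta<1$. This holds on every line $K^2=9\chi-\delta$ as soon as $\chi>5440\,\delta^2$. There we obtain a converse to Sommese's construction (Corollary \ref{strip}): \emph{each irreducible component of the moduli space is either a point, or parametrizes fibrations over one fixed curve $\Sigma\subset M_g$, with only the covering of $\Sigma$ and a finite twist varying.} In particular, a surface in this region without a fibration of small genus is rigid. The shape $K^2>\mathrm{const}\cdot\Delta^2$ of the region cannot be improved.

Along the way we prove the following inequality, which contains both the Bogomolov--Miyaoka--Yau inequality and the rigidity of ball quotients.

\begin{theo}\label{linear}
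A minimal surface of general type with positive index, i.e., with $K^2>2c_2$, satisfies
$$K^2+h^1(T_S)\le 3c_2 .$$
\end{theo}

The hypothesis is needed, since a product of two curves of genus $2$ has index $0$, $\Delta=4$ and $h^1(T_S)=6$. We make no claim that the numerical constants in the two theorems are optimal, and we do not classify the rigid surfaces.

The proof has two ingredients. The first is Reider's idea of studying the universal extension of $\Omega^1_S$, combined with the Higgs field used by Simpson \cite{Si} to prove the inequality $\Delta\geq0$. This occupies section 2, and shows that all deformations come from vector fields with poles on a curve of small degree. The second ingredient applies to actual families only. In section 3 we show that the logarithmic polar divisor of these vector fields is nef up to an explicit correction, and that its volume pays for the moduli. In section 4 we construct the pencil when the volume is zero. Section 5 contains the examples and the corollary.

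\section{The universal extension}

Here $S$ is any minimal surface of general type and $\Omega:=\Omega^1_S$. Degrees and slopes are taken with respect to $K$. Higgs sheaves are torsion free, and their stability is tested on subsheaves invariant under the Higgs field. We use three known results.

\begin{itemize}
\item[(A)] A rank one subsheaf of $\Omega$ has degree at most $K^2/2$ (cf. \cite{En}).
\item[(B)] $\Omega$ contains no big line bundle (Bogomolov, cf. \cite{BHPV}, VII.4).
\item[(C)] A Higgs bundle of rank $n$ which is stable for an ample class satisfies $2n\ch_2\le c_1^2$ (cf. \cite{Si}).
\end{itemize}

\begin{rem}
A $K$-semistable Higgs sheaf $A$ of rank $n$ and slope $\mu$ satisfies
\begin{equation}\label{bog}
2\ch_2(A)\le c_1(A)^2/n\le n\mu^2/K^2 .
\end{equation}
The second inequality is the Hodge index theorem. For the first, assume $A$ stable. It remains stable for $K+\epsilon H$, with $H$ ample and $\epsilon$ small, because $K$-degrees are integers and the $H$-degrees of subsheaves are bounded above. Then (C) applies to $A^{**}$, and $\ch_2(A)\le\ch_2(A^{**})$. In general let $A_i$ be the Jordan--H\"older factors, of ranks $n_i$. The classes $c_1(A_i)/n_i-c_1(A)/n$ are orthogonal to $K$, whence $\sum c_1(A_i)^2/n_i\le c_1(A)^2/n$.
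\end{rem}

Set $r:=h^1(T_S)$ and consider the universal extension
$$0\to\hol^r\to W\to\Omega\to0 .$$
Since $H^0(T_S)=0$, we have $\Hom(W,\hol)=0$. We make $G:=W\oplus\hol$ into a Higgs bundle by means of the composition
$$G\to \Omega=\hol\otimes\Omega\subset G\otimes\Omega,$$
where $\hol$ is the second summand. It has rank $r+3$ and the Chern classes of $\Omega$.

\begin{lemma}\label{sub}
Let $A\subset G$ be a saturated Higgs subsheaf, and let its image $\bar A\subset\Omega$ have rank $j$.

1) $c_1(\bar A)-c_1(A)$ is effective, and $\deg A\le jK^2/2$.

2) If $j>0$, then $A=W'\oplus\hol$ with $W'\subset W$, so that $\rk A\ge j+1$.
\end{lemma}

\begin{proof}
1) The kernel of $A\to\bar A$ is a subsheaf of $\hol^{r+1}$; now use (A).

2) By invariance $A$ meets the summand $\hol$, and being saturated it contains it.
\end{proof}

Let $0=A_0\subset A_1\subset\dots\subset A_l=G$ be the Harder--Narasimhan filtration. Its factors $G_i$ have ranks $n_i$ and slopes $\mu_i$, and by the lemma
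$$K^2/3\ge\mu_1>\dots>\mu_l\ge0,\qquad \textstyle\sum n_i\mu_i=K^2 .$$

\begin{prop}\label{support}
If $K^2>8\Delta$, there is an effective divisor $C$ with $K\cdot C\le2\Delta$ such that the map $H^1(T_S)\to H^1(T_S(C))$ is zero.
\end{prop}

\begin{proof}
Summing (\ref{bog}) over the factors gives
$$\mu_1\ge 2\ch_2(G)=(K^2-2\Delta)/3>K^2/4 .$$
If $j=\rk \bar A_1$, Lemma \ref{sub} yields $2j>n_1\ge j+1$. Hence $j=2$ and $n_1=3$, so $A_1=W'\oplus\hol$ where $W'$ is a rank two bundle injecting into $\Omega$. Let $C$ be the divisor of the determinant of $W'\to\Omega$. Then $K\cdot C=K^2-3\mu_1\le2\Delta$. By Cramer's rule $\Omega(-C)\subset W'$, so the universal extension splits over $\Omega(-C)$.
\end{proof}

The next lemma adapts an argument familiar from Lazarsfeld--Mukai bundles.

\begin{lemma}\label{rank}
Let $Q$ be a torsion free sheaf, generically generated by global sections, with $\Hom(Q,\hol)=0$ and $\deg Q<K^2$. Then
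$$\rk Q\le\phi(Q):=\tfrac12\deg Q-\ch_2(Q),$$
and $\rk Q+1\le\phi(Q)$ if $Q$ is not locally free.
\end{lemma}

\begin{proof}
We use induction on $n=\rk Q$. The sheaf $Q^{**}$ satisfies the same hypotheses, and $\phi(Q)=\phi(Q^{**})+\mathrm{length}(Q^{**}/Q)$. So we may assume $Q$ locally free, with $n\geq1$.

An injection $\hol^n\to Q$ is not an isomorphism, hence some nonzero section vanishes at a point. If $Z$ is the divisorial part of its zero scheme, we get
$$0\to\hol(Z)\to Q\to Q'\to0$$
with $Q'$ torsion free. Both $Z$ and $c_1(Q')$ are effective, so both have degree less than $K^2$, and $Q'$ satisfies the hypotheses.

If $Z=0$, then $Q'$ is not locally free and $\phi(Q)=\phi(Q')\ge n$. If $Z\ne0$, the index theorem gives $Z^2<K\cdot Z$. Then the integer $\phi(\hol(Z))=\frac12(K\cdot Z-Z^2)$ is positive, and again $\phi(Q)\ge n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
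Let $A=A_m$ collect the factors of slope at least $2$, and let $Q:=G/A$. By (\ref{bog}),
\begin{equation}\label{low}
2\ch_2(Q)\le 2\deg Q/K^2\le2 .
\end{equation}
Since $2\ch_2(G)=K^2-2c_2=3(K^2-8\chi)\ge3$, we get $\ch_2(A)>0$. In particular $A\ne0$ and $\deg Q<K^2$.

We claim that $\bar A$ has rank two. Otherwise, for each $1\le i\le m$ the sheaf $\bar A_i$ has rank one, and $\det A_i$ embeds in $\Omega$ by Lemma \ref{sub}. As $\deg A_i>0$, (B) gives $c_1(A_i)^2\le0$. Put $t_i:=\deg G_i/\sqrt{K^2}$, let $x_i$ be the component of $c_1(G_i)$ orthogonal to $K$, and set $e_i:=t_i-\sqrt{-x_i^2}$. Then $c_1(G_i)^2\le2t_ie_i$. By the triangle inequality, $c_1(A_i)^2\le 0$ implies $e_1+\dots+e_i\le0$. The numbers $t_i/n_i$ are positive and decreasing, so summation by parts gives
$$2\ch_2(A)\le 2\sum_{i\le m}\frac{t_i}{n_i}\,e_i\le0,$$
a contradiction.

Therefore $Q$ is a quotient of $W$, generically generated by $\hol^r$, and Lemma \ref{rank} applies to it. Consider the additive function
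$$\psi:=\tfrac12\deg-3\ch_2-\rk+\frac{3\deg}{K^2},\qquad \psi(G)=\Delta-r .$$
For $i\le m$, (\ref{bog}) gives $\psi(G_i)\ge n_i(\mu_i/2-1)(1-3\mu_i/K^2)\ge0$. By Lemma \ref{rank} and (\ref{low}),
$$\psi(Q)=\bigl(\phi(Q)-\rk Q\bigr)-2\ch_2(Q)+3\deg Q/K^2\ge0 .$$
Hence $r\le\Delta$.
\end{proof}

\section{The polar divisor}

In this section and the next, $S$ is the generic member of $\M$, and we assume $K^2>8\Delta$. Vector fields and differential forms are relative to $k$. As $k$ is abstractly isomorphic to $\C$, we have a divisor $C$ as in Proposition \ref{support}.

We describe deformations by derivations, as in \cite{Bu}. A \emph{lift} of $\partial\in\Der_\C(k)$ is a derivation of $k(S)$ extending $\partial$. It is \emph{regular} at a point if it preserves the local ring. Regular lifts exist locally, and their differences represent the Kodaira--Spencer class of $\partial$. This class vanishes in $H^1(T_S(C))$. So $\partial$ has a lift which differs from the local regular lifts by sections of $T_S(C)$. Lifting a basis in this way, we obtain a $k$-vector space $V$ of lifts which maps isomorphically onto $\Der_\C(k)$. Thus
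$$\dim V=\dim\M .$$

Let $\pi:X\to S$ be the minimal sequence of blow-ups such that the reduced inverse image $D$ of $C$ has only nodes. The elements of $V$ are regular on $X-D$. Let $D^-$ be the union of the negative definite connected components of $D$, and $D^+$ the union of the others.

\begin{lemma}\label{negdef}
If $v\in V$ is regular on $X-D^-$, then $v=0$.
\end{lemma}

\begin{proof}
The space $H:=H^0(X-D^-,5K_X)$ is finite dimensional. Indeed, the polar divisor $Z$ of one of its elements satisfies $-Z^2\le5K_X\cdot Z$, which leaves finitely many $Z$. Let $R$ be the graded algebra generated by $H$. Then $\operatorname{Proj}R$ is birational to $S$.

The Lie derivative $L_v$ is a derivation of $R$ which preserves the grading and extends $\partial:=v|_k$. So $\exp(\epsilon L_v)$ is an isomorphism between the base changes of $R$ along the two embeddings $\mathrm{id}$ and $\exp(\epsilon\partial)$ of $k$ in $k[[\epsilon]]$. The corresponding base changes of $S$ to $k((\epsilon))$ are birational, hence isomorphic by minimality. Therefore the two embeddings agree on $\C(\M)$, and $\partial=0$.
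\end{proof}

For a component $\Gamma$ of $D$ we set
$$\kappa(\Gamma):=(K_X+D)\cdot\Gamma=2p_a(\Gamma)-2+\Gamma\cdot(D-\Gamma).$$

\begin{rem}\label{minus2}
A smooth rational component with $\kappa(\Gamma)\le0$ has $\Gamma^2\le-2$. In fact $\Gamma^2<0$ as $X$ is of general type. A $(-1)$-curve is $\pi$-exceptional, and by minimality of $\pi$ it meets the rest of $D$ at least three times.

Consequently no connected component of $D^+$ is a chain of smooth rational curves, and $\kappa\ge-1$ on $D^+$. The components with $\kappa=-1$ are called \emph{tips}; they are smooth rational and contain one node of $D$. A component with $\kappa=0$ which meets another one is smooth rational and contains two nodes.
\end{rem}

Let $E:=T_X(-\log D)$. Take \'etale coordinates in which $D$ is $x=0$ or $xy=0$. For $v\in V$, let $\partial_0$ be the lift of $v|_k$ which kills $x$ and $y$. It is regular, and changes by a section of $E$ with the coordinates.

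\begin{defi}
The \emph{polar divisor} $P=P(V')$ of a subspace $V'\subset V$ is the least effective divisor supported on $D^+$ such that, along $D^+$, $v-\partial_0$ is a section of $E(P)$ for all $v\in V'$. The \emph{leading term} $\lambda(v)$ is the restriction of $v-\partial_0$ to the support of $P$. It is a well defined section of $E(P)$ there, and is linear in $v$.
\end{defi}

By Lemma \ref{negdef}, $P\ne0$ if $V'\ne0$. A pole of order $c\ge1$ is a logarithmic pole of order at most $c+1\le2c$. So $\pi_*P\le2C$ and
\begin{equation}\label{degree}
\pi^*K\cdot P\le4\Delta .
\end{equation}

Fix $V'\neq0$, and choose $v\in V'$ such that $\lambda=\lambda(v)$ is nonzero on every component $\Gamma$ of $P$. On the normalization of $\Gamma=\{x=0\}$ we have an exact sequence
\begin{equation}\label{seq}
0\to\hol(P)\xrightarrow{\ x\partial_x\ } E(P)\to\hol(P-K_X-D)\to0 .
\end{equation}
The image of $\lambda$ in the last term is its \emph{tangential part} on $\Gamma$. If this is nonzero then $P\cdot\Gamma\ge\kappa(\Gamma)$, and otherwise $P\cdot\Gamma\ge0$. So $P$ can be negative only on tips, where $P\cdot\Gamma\geq-1$. (The same sequence underlies the vanishing theorems of \cite{Wa}.)

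At a node $q$ of $D$ on $\Gamma$, write $\lambda(q)=a\,x\partial_x+b\,y\partial_y$ in a trivialization of $\hol(P)$. If $b\ne0$, the \emph{index} of $\Gamma$ at $q$ is $i_q(\Gamma):=a/b$. Suppose that $\Gamma$ is smooth, that $P\cdot\Gamma=\kappa(\Gamma)$, and that the tangential part is nonzero. Then the tangential part vanishes nowhere, so $\lambda$ splits (\ref{seq}). This gives a logarithmic connection on the conormal bundle of $\Gamma$, whose residues are the indices. The residue theorem yields the formula of Camacho and Sad \cite{CS}:
\begin{equation}\label{cs}
\Gamma^2=\sum_q i_q(\Gamma).
\end{equation}

\begin{defi}
A tip is \emph{bad} if $P\cdot\Gamma=-1$. A \emph{link} is a smooth rational component of $P$ with $\kappa(\Gamma)=P\cdot\Gamma=0$. A \emph{tail} is a maximal chain which starts with a bad tip and continues with links. A node $q$ is an \emph{entrance} of a component $\Gamma$ of $P$ if $i_q(\Gamma)$ is defined and is a rational number in $(-1,0]$.
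\end{defi}

A component with an entrance has nonzero tangential part.

\begin{lemma}\label{entrance}
1) Let $\Gamma$ be a bad tip, or a link with an entrance. If its remaining node lies on another component $\Gamma'$ of $P$, then it is an entrance of $\Gamma'$.

2) The tails are disjoint. Each is attached to a component of $P$ which is neither a tip nor a link, and the point of attachment is an entrance of this component.
\end{lemma}

\begin{proof}
1) In both cases the tangential part on $\Gamma$ is nonzero, so (\ref{cs}) applies. As $\Gamma^2\le-2$, the index of $\Gamma$ at the remaining node is less than $-1$. The index of $\Gamma'$ there is the reciprocal.

2) Let $R_1,\dots,R_l$ be a tail and $R_{l+1}$ the next component of $D$. The latter is not a link by maximality, and not a tip by Remark \ref{minus2}. This implies disjointness. Let $p_j$ be the coefficient of $R_j$ in $P$, and put $p_0:=1\le p_1$. The values of $P\cdot R_j$ give $p_{j+1}=-R_j^2\,p_j-p_{j-1}$ for $1\le j\le l$. So the $p_j$ are nondecreasing, and $p_{l+1}>0$. Now apply 1) along the tail.
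\end{proof}

The \emph{bark} of a tail (cf. \cite{Fu}) is the $\mathbb Q$-divisor supported on it which has degree $-1$ on $R_1$ and degree $0$ on the other $R_j$. Its coefficients lie in $(0,1)$. The coefficient of $R_l$ is $1/n$, where $n\ge2$ is the absolute value of the determinant of the chain. Let $N$ be the sum of the barks, and
$$P_+:=P-N .$$
This divisor is effective and has the same support as $P$. Both $P_+$ and $K_X+D-N$ have degree zero on the components of the tails.

\begin{prop}\label{gap}
The divisor $P_+$ is nef. If $\Gamma$ is a component of $P$ with $e:=P_+\cdot\Gamma>0$, then $e\ge1/42$, and the leading terms of the elements of $V'$ on $\Gamma$ span a space of dimension at most $170\,e$.
\end{prop}

\begin{proof}
Let $\Gamma$ be a component of $P$ outside the tails, and put $a:=P\cdot\Gamma$, $\kappa:=\kappa(\Gamma)$. Let $n_1,\dots,n_s$ be the determinants of the tails attached to $\Gamma$, so that $e=a-\sum1/n_j$.

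If $s=0$, then $e=a$ is a nonnegative integer. By (\ref{seq}) and $\kappa\geq-1$, the dimension in question is at most $2e+3$.

If $s\ge1$, Lemma \ref{entrance} gives $a\ge\kappa\ge s-2$. It also gives $a\ge1$, since $\Gamma$ is neither a tip nor a link. For $a\ge3$ we get $e\ge a-s/2\ge1/2$. For $a=2$ we have $s\le4$, so $e=0$ or $e\ge1/6$. For $a=1$ we have $s\le3$, and the least positive value of $e$ is $1-\frac12-\frac13-\frac17=\frac1{42}$.

The only case in which $e$ might be negative is $a=\kappa=1$, $s=3$. Then $\Gamma$ and its tails form a connected component of $D^+$. Let $\Gamma^*$ be the effective $\mathbb Q$-divisor on this component which contains $\Gamma$ with coefficient one and is orthogonal to the tails. The component is not negative definite, so $\Gamma^*$ is nef. Since $K_X$ is big and $D-N$ is effective,
$$e=(K_X+D-N)\cdot\Gamma=(K_X+D-N)\cdot\Gamma^*\ge0 .$$

Finally, for $s\geq1$, (\ref{seq}) bounds the dimension by
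$$(a+1)+(a-\kappa+1)\le2a-s+4\le2e+4,$$
and $2e+4\le170\,e$ when $e\ge1/42$.
\end{proof}

\begin{prop}\label{descent}
There is a subspace $V_0\subset V$ of codimension at most $\beta$ with $P_+(V_0)^2=0$.
\end{prop}

\begin{proof}
Suppose that $P_+=P_+(V')$ has positive square, and choose a component $\Gamma$ of $P$ with $e=P_+\cdot\Gamma>0$. The elements of $V'$ whose leading term vanishes on $\Gamma$ form a proper subspace $V''$, of codimension at most $170\,e$. The divisor $P''_+:=P_+(V'')$ is nef and $P''_+\le P-\Gamma$. As $N\cdot P_+=0$,
$$0\le P''_+\cdot P_+\le P_+^2-e .$$
By the index theorem, $(P''_+)^2\le(P_+^2-e)^2/P_+^2\le P_+^2-e$.

Starting from $V$ and repeating this step, we reach a subspace $V_0$ with $P_+(V_0)^2=0$ and of codimension at most $170\,P_+(V)^2$. By (\ref{degree}) and the index theorem, $P_+(V)^2\le16\Delta^2/K^2$.
\end{proof}

\section{The pencil}

We keep the above notation, and assume now that $V'\ne0$ and $P_+^2=0$. Then $P_+$ has degree zero on every component of $P$. Let $F$ be a connected component of the support of $P$, and $Z$ the part of $P_+$ supported on $F$. By Zariski's lemma, every proper subcurve of $F$ is negative definite.

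\begin{lemma}\label{star}
$F$ has a smooth component $\Gamma_0$ with $\kappa(\Gamma_0)>0=P\cdot\Gamma_0$, on which $\lambda$ is a nowhere vanishing multiple of $x\partial_x$. The rest of $F$ consists of disjoint chains of smooth rational curves of self-intersection at most $-2$. There are no tails in $F$, so $Z$ is the part of $P$ supported on $F$.
\end{lemma}

\begin{proof}
As $Z$ is nef and nonzero, $(K_X+D-N)\cdot Z\ge K_X\cdot Z>0$. So some component $\Gamma_0$ of $F$ has
$$(K_X+D-N)\cdot\Gamma_0>0=(P-N)\cdot\Gamma_0,$$
i.e., $\kappa(\Gamma_0)>P\cdot\Gamma_0$. The tangential part on $\Gamma_0$ therefore vanishes. So $\Gamma_0$ is not in a tail, and by Lemma \ref{entrance} no tail is attached to it. Hence $P\cdot\Gamma_0=0$, and $\lambda$ is a nowhere vanishing multiple of $x\partial_x$ on $\Gamma_0$. The curve $\Gamma_0$ is smooth, because at a node $\lambda$ would be proportional to both $x\partial_x$ and $y\partial_y$.

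A point where $\Gamma_0$ meets another component of $F$ is an entrance of that component, of index $0$. From there we follow links as long as possible. If we leave $F$ or arrive at a tip, we have described a chain as in the statement. Such a tip is not bad, since no tail is attached to $\Gamma_0$.

Otherwise we arrive at a component $\Gamma$ of $F$ which is neither a link nor a tip. By Lemma \ref{entrance} we arrive through an entrance, of index $i\in(-1,0]$. Thus $P\cdot\Gamma\ge\kappa(\Gamma)$ and $P\cdot\Gamma\ge1$. If $s$ tails are attached to $\Gamma$, then $P_+\cdot\Gamma=0$ gives
$$s-1\le\kappa(\Gamma)\le P\cdot\Gamma=\sum 1/n_j\le s/2 .$$
It follows that $s=2$ and $\kappa(\Gamma)=P\cdot\Gamma=1$, that $\Gamma$ is smooth rational with three nodes, and that the tails are two $(-2)$-curves $R,R'$. By (\ref{cs}), $\Gamma^2=i-\frac12-\frac12$, which forces $\Gamma^2=-1$. Then $(2\Gamma+R+R')^2=0$, although $\Gamma\cup R\cup R'$ is a proper subcurve of $F$. This is a contradiction.
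\end{proof}

\begin{prop}\label{fibration}
There are a fibration $f:X\to B$ over a smooth curve and an effective integral divisor $\mathfrak b$ on $B$ such that $P=f^*\mathfrak b$. The curve $D^-$ is contained in fibres, and $\dim V'\le\deg\mathfrak b$.
\end{prop}

\begin{proof}
Contract the chains of Lemma \ref{star}. By \cite{Ar} we obtain a normal projective surface $X'$, and $Z$ is the pull-back of a Cartier divisor $Z'=p\,\Gamma_0'$, where $\Gamma'_0$ is the image of $\Gamma_0$. Let $I_j\subset\hol_{X'}$ be the ideal of functions vanishing to order at least $j$ along $\Gamma_0'$.

Near $\Gamma_0'$ the derivation $v$ has no other polar curve. So by normality $v(I_j)\subset I_{j-p}$ for $j\ge p$. Let $\varphi$ be a local equation of $Z'$ and $u:=v(\varphi)$. On $\Gamma_0$, $u$ is $p$ times the coefficient of $x\partial_x$ in $\varphi\lambda$. Hence $u$ is a unit along $\Gamma_0'$. Since the tangential part vanishes, $v$ induces the map
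$$I_j/I_{j+1}\to I_{j-p}/I_{j-p+1},\qquad w\mapsto \frac jp\,\frac{uw}{\varphi},$$
which is bijective for $j\ge p$. Therefore, for each $n$,
$$v:\ I_p/I_{(n+1)p}\to\hol_{X'}/I_{np}$$
is an isomorphism of sheaves of abelian groups.

The preimages of the section $1$ define a formal function $h$ along $\Gamma_0'$, with $v(h)=1$. Locally $h\equiv\varphi/u$ modulo $I_{p+1}=\varphi I_1$, so $h$ is an equation of $Z'$. Thus $h^{-1},\dots,h^{-n}$ give $n$ independent sections of $\hol(nZ')/\hol$.

For $n>h^1(\hol_{X'})$ we get a nonconstant rational function with poles only on $\Gamma_0'$. As $Z'^2=0$, its zero divisor is disjoint from $\Gamma_0'$, so it is a morphism. The Stein factorization gives a fibration $f:X\to B$ having $F$ as the support of a fibre $f^*b$. By the theorem on formal functions, $h$ comes from $\widehat\hol_{B,b}$. Hence $Z$ is an integral multiple of $f^*b$.

The curve $D^-$ and the other connected components of $P$ are disjoint from $F$, so they lie in fibres of $f$. Applying the above to each connected component of $P$, we get $P=f^*\mathfrak b$.

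By (\ref{seq}), the leading terms on $\Gamma_0$ span a space of dimension one. Let $V''\subset V'$ be the hyperplane where they vanish. The divisor $P(V'')$ is smaller than $P$. It is supported on fibres, so its nef part has square zero. By what we have proved, $P(V'')=f^*\mathfrak b''$ with $\deg\mathfrak b''<\deg\mathfrak b$. The inequality $\dim V'\le\deg\mathfrak b$ follows by induction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If $K^2\le8\Delta$, then $\Delta\ge4$ and $\chi\le\Delta$. Catanese's bound \cite{Ca} gives
$$\dim\M\le10\chi+3K^2+108\le61\Delta\le\beta .$$
So we may assume $K^2>8\Delta$.

If $\dim\M>\beta$, the space $V_0$ of Proposition \ref{descent} is nonzero. Apply Proposition \ref{fibration} to it, and let $\Phi\subset S$ be the image of a general fibre of $f$. By (\ref{degree}),
$$(K\cdot\Phi)\dim V_0\le (K\cdot\Phi)\deg\mathfrak b\le4\Delta,$$
which proves 1).

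For 2), let $k_0\subset k$ be the field of common constants of $V_0$. Its transcendence degree over $\C$ is at most $\dim\M-\dim V_0\le\beta$. Let $\operatorname{Spec}R\subset M_g$ be an affine open set, defined over $\C$, which contains the moduli point of the generic fibre $X_\eta$. The ideal of $\Sigma$ is the kernel $J$ of $k\otimes_\C R\to k(B)$.

Each $v\in V_0$ is regular on $X_\eta$, so it restricts to a derivation $w$ of $H^0(\hol_{X_\eta})=k(B)$. The map $\mathrm{id}+\epsilon v$, with $\epsilon^2=0$, identifies the base changes of $X_\eta$ along $\mathrm{id}$ and $\mathrm{id}+\epsilon w$. Hence $w$ kills the image of $R$, and $J$ is stable under $v|_k\otimes1$.

Fix a $\C$-basis of $R$. The $k$-space $J$ is spanned by its elements of minimal support having one coefficient equal to $1$. Applying $v|_k\otimes 1$ to such an element gives an element of $J$ of smaller support, hence zero. So these elements have coefficients in $k_0$, and $\Sigma$ is defined over $k_0$.
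\end{proof}

\section{The examples and the strip}

We show first that neither term in the Main Theorem can be replaced by one of smaller order. The sign $\asymp$ denotes equality up to factors bounded above and below by absolute positive constants.

\begin{prop}\label{examples}
1) For all $n\ge2$ and $j\ge1$ there is an $\M$ with $K^2=45n+24j$ and $\Delta=12j$, whose members have a fibration with $K\cdot\Phi=6$, and such that $\dim\M=2j=\Delta/(K\cdot\Phi)$.

2) For all integers $1\le a\le n^2$ there is an $\M$ with
$$K^2\asymp n^4,\qquad\Delta\asymp an^2,\qquad\dim\M=4a^2-1,$$
such that the moduli image of any pencil on the generic member needs at least $4a^2-2$ parameters. Here $\Delta^2/K^2\asymp a^2$.
\end{prop}

\begin{proof}
A surface has only finitely many dominant maps onto a given surface of general type (cf. \cite{KO}). So in both constructions the parameters of the branch locus are moduli.

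1) We use the ball quotient $S_1$ of \cite{BC}, which has $K^2=45$ and $c_2=15$. It is a $(\mathbb Z/5)^2$-covering of the plane blown up in four points $P_0,\dots,P_3$, branched on the complete quadrangle and the exceptional curves. A general line through $P_0$ meets four branch curves, with local monodromies $(2,1)$, $(2,1)$, $(2,1)$, $(4,2)$. These generate a subgroup of order $5$. So the lines through $P_0$ induce a fibration of genus $4$ over a curve $B_0$ of genus $2$, which is a cyclic quintic covering of the line with three branch points.

Now make a base change of degree $n$ with $2j$ general simple branch points, as in \cite{So}. The canonical class is ample, $K^2=45n+24j$ and $c_2=15n+12j$.

2) Let $Y_0$ be Hirzebruch's ball quotient, the $(\mathbb Z/5)^5$-covering with the same branch locus (cf. \cite{Hi}). The lines through $P_0$ and through $P_1$ give a surjection $Y_0\to B_0\times B_0$, hence a surjection onto the Jacobian $(A,\Theta)$ of $B_0$. Let $\alpha:Y\to A$ be a connected component of its pull-back under multiplication by $n$. Then $Y\to Y_0$ is \'etale of degree $\asymp n^4$, while $\deg\alpha\asymp1$. For $L:=\alpha^*(a\Theta)$ we find $L^2\asymp a^2$ and $K_Y\cdot L\asymp an^2$.

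Let $S$ be the double covering $x^2=s$ of $Y$, where $s\in\alpha^*H^0(2a\Theta)$ is general. The branch curve is smooth and connected, $K_S$ is ample, and
$$K^2=2(K_Y+L)^2,\qquad\Delta=2K_Y\cdot L+10L^2 .$$
There are $4a^2-1$ parameters. For the generic member, write $s=s_0+\sum t_is_i$, where the $t_i$ form a transcendence basis of $k$.

Suppose that the moduli image of a pencil $S\dashrightarrow B$ is defined over $k_0\subset k$, and let $0\ne\partial\in\Der_{k_0}(k)$. Extend $\partial$ to a derivation of $k(B)$ which kills the functions coming from $M_g$. The Kodaira--Spencer class of the generic fibre along this derivation vanishes. So $\partial$ has a lift $v$ which is regular on the generic fibre. On $k(Y)$, it differs from the trivial lift $\partial\otimes1$ by a section of the pull-back of $T_Y$ to the generic fibre. This section is zero, because $\Omega^1_Y$ is ample.

Hence $v(x)=\partial s/2x$. As $\partial s$ is not proportional to $s$, $v$ has a pole along the ramification curve, which must then lie in a fibre. Let $z$ be a local parameter of $B$ at the corresponding point. The function $v(z)/z\in k(B)$ has a pole of order exactly two along the ramification curve. Its leading coefficient as a Laurent series in $z$ is therefore an injective $k$-linear function of $\partial$. So $\dim\Der_{k_0}(k)\le1$.
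\end{proof}

In 1) we have $\beta\to0$ as $n\to\infty$, so the linear term is needed. Part 2) shows the same for the quadratic term. Taking $a=1$ in 2), we also see that the first part of the next statement fails for some surfaces with $K^2\asymp\Delta^2$.

\begin{cor}\label{strip}
Assume $K^2>2720\,\Delta^2$.

1) Let $\M$ be an irreducible component of the moduli space, of positive dimension. Then its general members have fibrations $S_t\to B_t$, of genus $g\le2\Delta+1$, whose moduli maps all have as image one and the same curve $\Sigma\subset M_g$. Moreover $\dim\M\le2\Delta/(g-1)$.

2) A minimal surface with these invariants which has no fibration of genus at most $2\Delta+1$ is rigid.
\end{cor}

\begin{proof}
1) Here $\beta<1$, so the Main Theorem gives a pencil whose moduli image is defined over $\C$. By the index theorem $\Phi^2\le16\Delta^2/K^2<1$. So the pencil has no base points, and $K\cdot\Phi=2g-2$. The bounds on $g$ and on $\dim \M=\dim V_0$ follow from the proof of the Main Theorem. The image $\Sigma$ is a curve, because isotrivially fibred surfaces satisfy $K^2\le8\chi$ (cf. \cite{Se}).

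2) If the surface is not rigid, it lies on a component as in 1). By specializing the fibres, we cover it with curves of canonical degree at most $4\Delta$. A moving irreducible component $\Phi_0$ of these curves satisfies $0\le\Phi_0^2\le16\Delta^2/K^2<1$. So it is a fibre of a fibration of genus at most $2\Delta+1$.
\end{proof}

If the general curve of $\Sigma$ has no automorphisms, the surfaces $S_t$ in 1) are birational to the pull-backs of one fixed fibration along the coverings $B_t\to\Sigma$. In general they are twists of such pull-backs by the finite automorphism group of the fibre. In this region, then, Sommese's construction accounts for all the moduli.

\end{document}
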